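\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\pv}{p_{\mathrm{var}}}
\newcommand{\ps}{p_{\mathrm{Sh}}}
\newcommand{\TMT}{T_{\mathrm{MT}}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\gap}{\operatorname{gap}}

\title{Tight Logarithmic Gaps for the Variable Lov\'asz Local Lemma\\
and the Moser--Tardos Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
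\maketitle

\begin{abstract}
We determine the largest possible gap between the variable version of the
Lov\'asz Local Lemma and Shearer's bound. At dependency degree at most
$\Delta$, the ratio of the two symmetric thresholds has supremum
$(\ee+o(1))\ln\Delta$, and bipartite dependency graphs attain this value
asymptotically. This answers the symmetric form of a question of He, Li, Liu,
Wang, and Xia. The lower bound comes from a new local lemma. If each variable
is shared by at most two events and the balls of the dependency graph grow at
rate $\Delta^{o(1)}$, then events of probability $(1-o(1))\ln\Delta/\Delta$ can
always be avoided. No graph of maximum degree $\Delta$ permits a larger leading
term.

We also show that the Moser--Tardos algorithm loses a factor of the same order.
On event--variable graphs where probability $(1-\eps)\ln\Delta/\Delta$
guarantees a solution, we construct systems of $m$ events, each of probability
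at most $(1+\eps)/\Delta$, that need $2^{m^{1-\eps}}$ resampling steps under
every selection rule. The multiplicative slack that makes the algorithm
efficient on all systems of degree at most $\Delta$ is therefore
$\Theta(\log\Delta)$. Both results exploit the difference between changing one
variable of an event and resampling all of them.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}
\label{sec:intro}

The Lov\'asz Local Lemma (LLL) is one of the basic tools of probabilistic
combinatorics~\cite{EL75,Spe77}. It shows that many bad events can be avoided
at once if each is unlikely and depends on few of the others. In the symmetric
form, events of probability at most $p$ with a dependency graph of maximum
degree $\Delta$ can be avoided whenever
\[
  \ee p(\Delta+1)\le1 .
\]
Shearer found the exact criterion for the case in which only the dependency
graph $G$ is known~\cite{She85}. We write $\ps(G)$ for the resulting threshold
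on $p$.

In most applications more is known: the events are functions of independent
variables. The bipartite \emph{event--variable graph} $H$ records which events
read which variables, and it determines a dependency graph $G(H)$. Let $\pv(H)$
be the threshold below which every event system on $H$ can be avoided. Then
$\pv(H)\ge\ps(G(H))$, and Kolipaka and Szegedy observed that the inequality is
strict for the $4$-cycle~\cite{KS11}.

He, Li, Liu, Wang, and Xia began the systematic study of this \emph{variable
LLL}~\cite{HLLWX17}. They described its boundary by a mathematical program,
proved that determining the boundary is $\#$P-hard, and found it explicitly
when $G(H)$ is a tree or a cycle. There is no gap to Shearer's bound for trees,
and there is a gap whenever $G(H)$ has an induced cycle of length at least
four. They also asked how much better the variable LLL can be. The solved cases
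say little about this, since trees have no gap and cycles have degree two. To
our knowledge, no published result rules out that Shearer's bound is always
correct up to an absolute constant.

The variable setting is also where the LLL becomes algorithmic. The
Moser--Tardos (MT) algorithm samples all variables and then repeatedly
resamples the variables of a violated event~\cite{MT10}. Kolipaka and Szegedy
proved that it is efficient up to Shearer's bound~\cite{KS11}. Harris went
beyond that bound using information about how events disagree on
variables~\cite{Har16}. He, Li, and Sun went beyond it for every nonchordal
dependency graph, with a margin of about $10^{-22}$ on the square
lattice~\cite{HLS23}. As they record, Szegedy conjectured that MT is efficient
in the whole region of the variable LLL~\cite{Sze13}. Catarata et al.\ studied
the limits of the algorithm experimentally~\cite{CCSSVZ17}.

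A useful perspective comes from recent work of Gao, He, and Jiang on
3-CNF~\cite{GHJ26}. They consider Tseitin formulas, which have a variable on
each edge of a graph and a parity constraint at each vertex. Flipping one
variable affects one neighboring constraint. Resampling a whole constraint
randomizes all its neighbors, and on locally sparse graphs this keeps
violations alive for exponential time. Their formulas have violation
probability $1/2$ per parity constraint and were not designed to lie in any
local lemma region. We show that the same contrast governs the following three
questions.
\begin{enumerate}
  \item \textbf{The Size of the Gap:} How large can $\pv(H)/\ps(G(H))$ be at
  dependency degree $\Delta$?
  \item \textbf{The Threshold at Large Degree:} Can $\pv(H)$ be determined
  asymptotically on a broad class of graphs with large degree and many cycles?
  \item \textbf{The Slack Required by MT:} By what factor must the
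  probabilities lie below $\pv(H)$ for MT to be efficient? Does some absolute
  constant suffice?
\end{enumerate}

\subsection{Our results}

We answer the first two questions asymptotically and the third up to a factor
of $\ee$. Let $\gap(\Delta)$ be the supremum of $\pv(H)/\ps(G(H))$ over all $H$
whose dependency graph has maximum degree at most $\Delta$.

\begin{theorem}
\label{thm:gap}
As $\Delta\to\infty$,
\[
  \gap(\Delta)=(\ee+o(1))\ln\Delta .
\]
The lower bound is attained with bipartite dependency graphs $G$, and it
remains valid if $\pv(H)$ is replaced by its infimum over all $H$ with
$G(H)=G$.
\end{theorem}

The main ingredient is a local lemma for \emph{edge systems}. An edge system on
a graph $G$ has an independent variable on each edge and on each vertex. The
event at a vertex $v$ reads the variables on $v$ and on the edges at $v$. If
$G$ is triangle-free, every event system with dependency graph $G$ has this
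form. We call $G$ a \emph{$(\Delta,D)$-graph} if its maximum degree is at most
$\Delta$ and its balls satisfy
\[
  |\Ball_{t+1}(v)|\le\Delta D^{t}
  \qquad\text{for every vertex $v$ and every $t\ge1$}.
\]

\begin{theorem}
\label{thm:lll}
For every $\eps\in(0,1)$ there is $\Delta_0$ with the following property. Let
$\Delta\ge\Delta_0$, let $1\le D\le\Delta^{1-\eps}$, and let $G$ be a
$(\Delta,D)$-graph with $m$ vertices. If all events of an edge system on $G$
have probability at most
\[
  p=(1-\eps)\frac{\ln(\Delta/D)}{\Delta},
\]
then with probability at least $\ee^{-(1+\eps)pm}$ none of them occurs.
\end{theorem}

A single vertex of degree $\Delta$ forces $\pv\le\ln\Delta/\Delta$
(Proposition~\ref{prop:star}). Hence the threshold for edge systems is
$(1+o(1))\ln\Delta/\Delta$ on every graph of maximum degree $\Delta$ and growth
rate $D=\Delta^{o(1)}$. For example, take an $n\times n$ matrix with
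independent entries and one event for each row and each column. Here
$G=K_{n,n}$ and the threshold is $(1+o(1))\ln n/n$, whereas Shearer's bound is
$(1+o(1))\ln2/n$. Growth conditions have been used before to derandomize MT
under the classical criterion~\cite{CGMPT22}. Here they improve the criterion
itself.

In contrast, MT need not benefit from slow growth by more than a constant
factor. We write $\TMT$ for its number of resampling steps.

\begin{theorem}
\label{thm:bipartite}
Fix $\eps\in(0,1)$ and a sufficiently large even $\Delta$. There is an explicit
infinite family of bipartite graphs $G$ of maximum degree $\Delta$ such that,
writing $m$ for the number of vertices:
\begin{enumerate}
  \item every event system with dependency graph $G$ and probabilities at most
  $(1-\eps)\ln\Delta/\Delta$ can be avoided;
  \item for one such system, all events have probability $2/\Delta$, and MT
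  with the least-index rule satisfies $\TMT\ge1.01^{m/\Delta}$ with probability
  $1-o(1)$.
\end{enumerate}
\end{theorem}

This lower bound concerns one standard selection rule. The next theorem holds
for all of them, including rules that inspect the values of all variables.

\begin{theorem}
\label{thm:every-rule}
Fix $\eps\in(0,1)$ and a sufficiently large $\Delta$. There is an infinite
family of graphs $G$ of maximum degree at most $\Delta$ such that, writing $m$
for the number of vertices:
\begin{enumerate}
  \item every edge system on $G$ with probabilities at most
  $(1-\eps)\ln\Delta/\Delta$ can be avoided;
  \item for one edge system on $G$, all events have probability at most
  $(1+\eps)/\Delta$, and under every adaptive selection rule
  $\TMT\ge2^{m^{1-\eps}}$ with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

Call $C$ a \emph{sufficient slack} for degree $\Delta$ if MT has expected
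running time polynomial in $m$ on all systems with dependency degree at most
$\Delta$ and probabilities at most $\pv(H)/C$.

\begin{corollary}
\label{cor:slack}
For large $\Delta$, the slack $\ee\ln\Delta+1$ is sufficient under every
selection rule. For each fixed $\eps>0$ and large $\Delta$, the slack
$(1-\eps)\ln\Delta$ is not sufficient under any rule.
\end{corollary}

Thus the relation conjectured in~\cite{Sze13} does not hold even up to a
constant factor, and the worst-case loss has order exactly $\log\Delta$.

\subsection{Technique overview}

The classical proof of the LLL bounds the probability of an event $A_v$
conditioned on the avoidance of other events. It does so by deleting all
neighbors of $v$, which frees all variables of $A_v$ at once. This costs a
factor of about $\ee^{\Delta p}$, and the induction closes only if
$\Delta p\le1/\ee$.

We keep the induction but treat the variables of $A_v$ one at a time
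(Section~\ref{sec:lll}). As with a single flip on a Tseitin formula, each step
involves one neighbor. This yields an exact identity for the effect of the
conditioning in terms of a Doob martingale. Entropy then limits the effect in
two ways. An event of probability $p$ carries only $\ln(1/p)$ units of
information, so it can be strongly tied to few of its edges on average. For the
same reason, the martingale has small quadratic variation. Such entropy bounds
are familiar from Chang's inequality~\cite{IMR14} and from read-$k$
families~\cite{GLSS15}. The strong ties form a nonnegative matrix with tiny
column sums, and slow growth prevents its powers from accumulating in one
neighborhood. As a result, conditioning raises the probability of a typical
event by a factor of only $1+o(1)$.

For the lower bounds on MT, we use the parity construction of Gao, He, and
Jiang~\cite[Section~5]{GHJ26} over $\mathbb Z_k$, with one forbidden value per
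vertex. Each event has probability $1/k$, and resampling it still randomizes
all its neighbors. It therefore creates about $\Delta/k$ violations. To place
the system in the region of Theorem~\ref{thm:lll}, we replace each vertex of a
bounded-degree graph by a large block. This raises the degree and leaves the
growth rate bounded.

On a blown-up path, the first violated block behaves like a biased random walk
(Section~\ref{sec:path}). For arbitrary rules we follow~\cite{GHJ26} in
choosing a locally sparse base graph (Section~\ref{sec:every-rule}). Their
duality with the voter model needs a uniformly random choice of constraint, so
we use a counting argument instead. Shortly before termination, more violations
are created than can be resampled or erased, unless many blocks are selected
repeatedly. An $\ell^r$ estimate shows that such repetitions are rare.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the definitions and proves the universal upper
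bound and two entropy lemmas. Section~\ref{sec:lll} proves the new local lemma,
and Section~\ref{sec:gap} applies it to determine the gap to Shearer's bound.
Sections~\ref{sec:path} and~\ref{sec:every-rule} contain the two lower bounds
for MT. Section~\ref{sec:conclusion} lists the remaining questions.

\section{Preliminary}
\label{sec:prelim}

\subsection{Event systems and thresholds}

All graphs are finite and simple. We write $N(v)$ for the set of neighbors of
$v$, put $N[v]=N(v)\cup\{v\}$, and let $\Ball_t(v)$ be the set of vertices at
distance at most $t$ from $v$.

An \emph{event system} on an event--variable graph $H$ consists of independent
variables, with arbitrary distributions, and of events $A_v$, each determined
by the variables adjacent to $v$ in $H$. Two events are adjacent in $G(H)$ if
they share a variable. The system is \emph{avoidable} if with positive
probability no event occurs. The threshold $\pv(H)$ is the supremum of all $p$
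such that every system on $H$ with probabilities at most $p$ is avoidable.

For a graph $G$, let $\Xi_G(p)=\sum_I(-p)^{|I|}$, where $I$ ranges over the
independent sets. Shearer's theorem~\cite{She85} states that all events of
probability at most $p$ with dependency graph $G$, in arbitrary probability
spaces, are avoidable if and only if $\Xi_{G'}(p)>0$ for every induced subgraph
$G'$ of $G$. The threshold $\ps(G)$ is the supremum of such $p$. By the
symmetric LLL, a graph of maximum degree $\Delta$ satisfies
\begin{equation}
  \ps(G)\ge\frac1{\ee(\Delta+1)} .
  \label{eq:classical}
\end{equation}

In an edge system, we write $X_{uv}$ for the variable on the edge $uv$ and
$X_v$ for the variable on the vertex $v$. The event $A_v$ is determined by
\[
  R_v=\bigl(X_v,(X_{uv})_{u\in N(v)}\bigr).
\]
If $G$ is triangle-free, a variable of any system with dependency graph $G$ is
read by at most two events. Merging variables that are read by the same events
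then produces an edge system on $G$.

\subsection{The algorithm and selection rules}

\begin{definition}[Moser--Tardos algorithm]
Sample all variables independently. While some event occurs, select one such
event and replace all its variables by fresh independent samples.
\end{definition}

An occurring event is called \emph{violated}. An \emph{adaptive} selection rule
may use the entire past and its own randomness, but no future samples. The
\emph{least-index} rule selects the first violated event in a fixed order. If
there are $m$ events and $\ee p(\Delta+1)\le1$, then $\E[\TMT]=O(m)$ under
every rule~\cite{MT10}.

\subsection{A universal upper bound}

\begin{proposition}
\label{prop:star}
If $G(H)$ has maximum degree $\Delta\ge3$, then $\pv(H)\le\ln\Delta/\Delta$.
\end{proposition}

\begin{proof}
Let $p=\ln\Delta/\Delta$, let all variables be uniform on $[0,1]$, and choose
an event $v$ with $\Delta$ neighbors. Assign each neighbor to one variable that
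it shares with $v$. If a variable $x$ receives $d_x$ neighbors, split
$[0,\min\{1,d_xp\}]$ into $d_x$ intervals of length at most $p$. The event of
each of these neighbors is that $x$ lies in the corresponding interval. Let
$A_v$ be the event that none of its neighbors occurs, and let all other events
be empty. Then $A_v$ is determined by the variables of $v$, and
\[
  \Prob(A_v)=\prod_x(1-d_xp)^+\le\ee^{-\Delta p}=\frac1\Delta\le p .
\]
These events cover the whole space.
\end{proof}

\subsection{Two entropy lemmas}

Let $\varphi(t)=t\ln t-t+1$ for $t\ge0$. This function is nonnegative. It
satisfies $\varphi(t)\ge t$ for $t\ge\ee^2$, and $\varphi(t)\ge(1-t)^2/2$ for
$t\le1$.

\begin{lemma}
\label{lem:heavy}
Let $X_1,\dots,X_k$ be independent, let $A$ be an event of probability $p>0$,
and let $Q_i=\{\Prob(A\mid X_i)>\ee^2p\}$. Then
\[
  \sum_{i=1}^k\Prob(A\cap Q_i)\le p\ln(1/p).
\]
\end{lemma}

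\begin{proof}
The variables $g_i=\Prob(A\mid X_i)/p$ are independent and have mean one.
Jensen's inequality gives
\[
  \sum_i\E[\ln g_i\mid A]\le\ln\E\Bigl[\prod_ig_i\Bigm|A\Bigr]\le\ln(1/p).
\]
On the other hand,
$\E[\ln g_i\mid A]=\E[g_i\ln g_i]=\E[\varphi(g_i)]\ge\E[g_i\one_{Q_i}]
=\Prob(A\cap Q_i)/p$.
\end{proof}

\begin{lemma}
\label{lem:martingale}
Let $f_0,\dots,f_k$ be a martingale in $[0,1]$ with constant initial value
$f_0=\mu>0$. Put $f^*=\max_jf_j$ and $\psi_j=((f_{j-1}-f_j)^+)^2/f_{j-1}$, with
$0/0=0$. Then $0\le\psi_j\le1$, and
\[
  \E[f^*]\le\mu\bigl(1+\ln(1/\mu)\bigr),
  \qquad
  \sum_{j=1}^k\E[\psi_j]\le2\mu\ln(1/\mu).
\]
\end{lemma}

\begin{proof}
We have $\psi_j\le f_{j-1}\le1$. The bound on $\E[f^*]$ follows by integrating
$\Prob(f^*\ge t)\le\min\{1,\mu/t\}$ over $t\in[0,1]$. Finally,
\[
  \E[\psi_j]\le2\E\bigl[f_{j-1}\varphi(f_j/f_{j-1})\bigr]
  =2\E[f_j\ln f_j]-2\E[f_{j-1}\ln f_{j-1}].
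\]
Sum over $j$ and use $f_k\ln f_k\le0$.
\end{proof}

\section{A Local Lemma for Graphs of Slow Growth}
\label{sec:lll}

In this section, we prove Theorem~\ref{thm:lll}. Let $G=(V,E)$. The parameter
$\eps$ is fixed and $\Delta$ is large. Every $o(1)$ term is uniform in $D$, in
$G$, and in the event system. Set
\[
  \ell=\ln\Delta,\qquad \gamma=\ell^{-2},\qquad M=(\Delta/D)^{1-\eps/2}.
\]
Since $\Delta/D\ge\Delta^\eps$, we have $1/\Delta\le p\le\ell/\Delta$. Moreover,
$M\le\Delta^{1-\eps/2}$ and $\Delta^\gamma=1+o(1)$. By concavity, any
$k\le\Delta$ nonnegative numbers satisfy
\begin{equation}
  \sum_{i=1}^ky_i^{1-\gamma}
  \le\Delta^\gamma\Bigl(\sum_{i=1}^ky_i\Bigr)^{1-\gamma}.
  \label{eq:concavity}
\end{equation}
We may assume that $\Prob(A_v)=p$ for every $v$. To arrange this, append an
independent uniform number to $X_v$ and use it to enlarge $A_v$.

\subsection{The weights}

For each ordered pair $(v,u)$ of adjacent vertices, define
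\[
  Q_{vu}=\{\Prob(A_u\mid X_{uv})>\ee^2p\},\qquad
  \eta_{vu}=\Prob(A_u\cap Q_{vu}),\qquad
  K_{vu}=2M\eta_{vu}^{1-\gamma}.
\]
Put $K_{vu}=0$ for all other pairs. Lemma~\ref{lem:heavy} gives
$\sum_{v\in N(u)}\eta_{vu}\le p\ell\le\ell^2/\Delta$. By~\eqref{eq:concavity},
every column sum of $K$ is therefore at most
\[
  s=\frac{3M\ell^2}{\Delta},
  \qquad\text{where}\qquad
  sD=3\ell^2(\Delta/D)^{-\eps/2}\le3\ell^2\Delta^{-\eps^2/2}.
\]
In particular $s\le sD=o(1/\ell)$, and we may define
\[
  w=\Bigl(1+\frac1\ell\Bigr)\sum_{t\ge0}K^t\one,
  \qquad
  x_v=w_vp^{1-\gamma}.
\]
These weights satisfy
\begin{equation}
  w_v=1+\frac1\ell+(Kw)_v\ge1 .
  \label{eq:fixed-point}
\end{equation}

\begin{lemma}[Size of the weights]
\label{lem:weights}
We have $\max_vx_v=o(1)$ and $\sum_vx_v\le(1+o(1))pm$. For every $v$,
\begin{equation}
  \prod_{u\in N[v]}(1-x_u)^{-1}\le M .
  \label{eq:neighborhood}
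\end{equation}
\end{lemma}

\begin{proof}
The column sums of $K^t$ are at most $s^t$, and $(K^t)_{vu}=0$ if
$\operatorname{dist}(u,v)>t$. Thus every $U\subseteq V$ satisfies
\[
  \sum_{v\in U}(K^t\one)_v\le s^t\,|\{u:\operatorname{dist}(u,U)\le t\}|.
\]
Taking $U=V$ gives $\sum_vw_v\le(1+o(1))m$. If $U\subseteq N[v]$ and $t\ge1$,
the right-hand side is at most $\Delta(sD)^t$. Taking $U=\{v\}$ and $U=N[v]$ in
turn, we obtain
\[
  w_v\le2+4\Delta sD,
  \qquad
  \sum_{u\in N[v]}w_u\le(1+o(1))\Delta .
\]
Now $p^{1-\gamma}=(1+o(1))p$ and $p\le\ell/\Delta$. The first two assertions
follow, and
\[
  \sum_{u\in N[v]}-\ln(1-x_u)\le(1+o(1))\Delta p
  =(1+o(1))(1-\eps)\ln(\Delta/D)\le\ln M .
  \qedhere
\]
\end{proof}

\subsection{Changing one variable at a time}

For $S\subseteq V$, let $I_S$ be the indicator that no event $A_u$ with
$u\in S$ occurs, and let $Z(S)=\E[I_S]$.

Fix $v\notin S$ and a function $f$ of $R_v$ with values in $[0,1]$ and mean
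$\mu$. Write $T=S\cap N(v)=\{u_1,\dots,u_k\}$, and define
\[
  f_j=\E[f\mid X_{vu_1},\dots,X_{vu_j}],
  \qquad
  O_j=\one_{A_{u_j}}I_{S\setminus\{u_j\}} .
\]
Thus $O_j$ indicates that $A_{u_j}$ is the only violated event in $S$.

\begin{lemma}[The single-variable identity]
\label{lem:identity}
With this notation,
\[
  \E[fI_S]=\mu Z(S)+\sum_{j=1}^k\E[(f_{j-1}-f_j)O_j].
\]
\end{lemma}

\begin{proof}
Since $v\notin S$, the only variables of $R_v$ that occur in $I_S$ are
$X_{vu_1},\dots,X_{vu_k}$. Hence $\E[fI_S]=\E[f_kI_S]$. The variable $X_{vu_j}$
does not occur in $I_{S\setminus\{u_j\}}$, and integrating $f_j$ over it gives
$f_{j-1}$. Therefore $\E[(f_j-f_{j-1})I_{S\setminus\{u_j\}}]=0$. Since
$I_S=I_{S\setminus\{u_j\}}-O_j$, it follows that
\[
  \E[(f_j-f_{j-1})I_S]=\E[(f_{j-1}-f_j)O_j].
\]
Summing over $j$ proves the identity.
\end{proof}

\subsection{The induction}

The induction concerns all test functions of $R_v$, because we shall apply it
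to $f^*$ and $\psi_j$ as well as to the events themselves.

\begin{proposition}
\label{prop:induction}
For every $S\subseteq V$, every $v\notin S$, and every function $f$ of $R_v$
with values in $[0,1]$,
\begin{equation}
  \E[fI_S]\le w_v\,(\E[f])^{1-\gamma}\,Z(S).
  \label{eq:induction}
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $|S|$. The case $S=\varnothing$ follows from $w_v\ge1$.
Suppose that~\eqref{eq:induction} holds for all proper subsets of $S$. If
$u\in S$ and $S'\subseteq S\setminus\{u\}$, the test function $\one_{A_u}$
gives $Z(S'\cup\{u\})\ge(1-x_u)Z(S')$. Consequently,
\begin{equation}
  Z(S\setminus U)\le Z(S)\prod_{u\in U}(1-x_u)^{-1}
  \qquad\text{for all }U\subseteq S .
  \label{eq:removal}
\end{equation}
By~\eqref{eq:neighborhood}, the product is at most $M$ whenever $U$ lies in one
closed neighborhood.

Fix $v$ and $f$, and use the notation of Lemma~\ref{lem:identity}. Since $f$ is
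independent of $I_{S\setminus T}$, we have
$\E[fI_S]\le\mu Z(S\setminus T)\le\mu MZ(S)$. If $\mu\le\ee^{-\ell^3}$, then
$\mu M\le\mu\ee^{\ell}\le\mu^{1-\gamma}$, and~\eqref{eq:induction} follows. We
may thus assume that $\ln(1/\mu)\le\ell^3$. Lemma~\ref{lem:martingale} then
gives
\begin{equation}
  \E[f^*]\le2\ell^3\mu,
  \qquad
  \sum_j\E[\psi_j]\le2\ell^3\mu .
  \label{eq:martingale-bounds}
\end{equation}

Put $\kappa=\ell^{-6}$ and $Q_j=Q_{vu_j}$. Pointwise,
\[
  f_{j-1}-f_j\le f_{j-1}\one_{Q_j}+\kappa f^*+\kappa^{-1}\psi_j\one_{Q_j^c}.
\]
Indeed, the first term suffices on $Q_j$. Outside $Q_j$, the second term
suffices if $f_{j-1}-f_j\le\kappa f_{j-1}$, and the third suffices otherwise.
We multiply by $O_j$ and bound the three resulting sums.

\paragraph{The first sum.}
We have $O_j\le\one_{A_{u_j}}I_{S\setminus T}$. The function $f_{j-1}$ depends
only on $X_{vu_1},\dots,X_{vu_{j-1}}$, and none of these variables occurs in
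$A_{u_j}$, in $Q_j$, or in $I_{S\setminus T}$. Applying the induction
hypothesis at the vertex $u_j$ gives
\[
  \E[f_{j-1}\one_{Q_j}O_j]
  \le\mu\,\E[\one_{A_{u_j}\cap Q_j}I_{S\setminus T}]
  \le\mu\,w_{u_j}\eta_{vu_j}^{1-\gamma}Z(S\setminus T).
\]
Using $Z(S\setminus T)\le MZ(S)$ and the definition of $K$, we obtain
\begin{equation}
  \sum_j\E[f_{j-1}\one_{Q_j}O_j]\le\tfrac12(Kw)_v\,\mu Z(S).
  \label{eq:first-sum}
\end{equation}

\paragraph{The second sum.}
The numbers $-\ln(1-x_u)$, for $u\in T$, are at most one and have sum at most
$\ln M\le\ell$. We can therefore partition $T$ greedily into at most $\ell+1$
nonempty parts, in each of which their sum is at most two. Let $U$ be one part.
At most one $O_j$ is nonzero, so $\sum_{j:u_j\in U}O_j\le I_{S\setminus U}$.
The induction hypothesis at $v$, together with~\eqref{eq:removal}
and~\eqref{eq:martingale-bounds}, gives
\[
  \E[f^*I_{S\setminus U}]\le2\ell^3\ee^2\,w_v\mu^{1-\gamma}Z(S).
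\]
Summing over the parts yields
\begin{equation}
  \kappa\sum_j\E[f^*O_j]\le30\ell^{-2}\,w_v\mu^{1-\gamma}Z(S).
  \label{eq:second-sum}
\end{equation}

\paragraph{The third sum.}
Let $S_j=S\setminus N[u_j]$, so that $O_j\le\one_{A_{u_j}}I_{S_j}$. Apart from
$X_{vu_j}$, no variable of $R_{u_j}$ occurs in $\psi_j$, in $Q_j$, or in
$I_{S_j}$. Integrating out these variables replaces $\one_{A_{u_j}}$ by
$\Prob(A_{u_j}\mid X_{vu_j})$, which is at most $\ee^2p$ outside $Q_j$. The
induction hypothesis at $v$ and~\eqref{eq:removal} now give
\[
  \E[\psi_j\one_{Q_j^c}O_j]\le\ee^2p\,\E[\psi_jI_{S_j}]
  \le\ee^2pM\,w_v(\E[\psi_j])^{1-\gamma}Z(S).
\]
Sum over $j$ using~\eqref{eq:concavity} and~\eqref{eq:martingale-bounds}. Since
$pM\le\ell\Delta^{-\eps/2}$, we get
\begin{equation}
  \kappa^{-1}\sum_j\E[\psi_j\one_{Q_j^c}O_j]
  \le O\bigl(\ell^{10}\Delta^{-\eps/2}\bigr)\,w_v\mu^{1-\gamma}Z(S)
  \le\ell^{-2}\,w_v\mu^{1-\gamma}Z(S).
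  \label{eq:third-sum}
\end{equation}

\medskip
Substituting \eqref{eq:first-sum}--\eqref{eq:third-sum} into
Lemma~\ref{lem:identity} and using $\mu\le\mu^{1-\gamma}$ gives
\[
  \E[fI_S]\le\Bigl(1+\tfrac12(Kw)_v+31\ell^{-2}w_v\Bigr)\mu^{1-\gamma}Z(S).
\]
For $\ell\ge32$ we have $(1-31\ell^{-2})(1+1/\ell)\ge1$ and
$1-31\ell^{-2}\ge1/2$. By~\eqref{eq:fixed-point}, the expression in parentheses
is then at most $w_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lll}]
Add the events one at a time and apply Proposition~\ref{prop:induction} with
$f=\one_{A_v}$. By Lemma~\ref{lem:weights},
$Z(V)\ge\prod_v(1-x_v)\ge\exp(-(1+o(1))pm)$.
\end{proof}

\section{The Largest Gap to Shearer's Bound}
\label{sec:gap}

In this section, we prove Theorem~\ref{thm:gap}. We first introduce the graphs
used in all our constructions.

\subsection{Blow-ups}

Let $B$ be a graph. The blow-up $B[n]$ replaces each vertex of $B$ by a
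\emph{block} of $n$ pairwise nonadjacent vertices, and each edge by a complete
bipartite graph between the two blocks. The blow-up $B[K_n]$ also contains all
edges inside each block.

\begin{corollary}
\label{cor:blow-up}
Fix $d\ge1$ and $\eps\in(0,1)$, and let $\Delta$ be sufficiently large. Suppose
that $B$ has maximum degree $d$ and that $G\in\{B[n],B[K_n]\}$ has maximum
degree at most $\Delta$. Then every edge system on $G$ with probabilities at
most $(1-\eps)\ln\Delta/\Delta$ is avoidable.
\end{corollary}

\begin{proof}
We have $dn\le\Delta$. For $t\ge1$, a ball of radius $t+1$ in $G$ meets at most
$(d+1)^{t+1}$ blocks, so its size is at most
$2\Delta(d+1)^t\le\Delta(2d+2)^t$. Apply Theorem~\ref{thm:lll} with $D=2d+2$
and with $\eps/2$ in place of $\eps$.
\end{proof}

The size of $B$ plays no role in how large $\Delta$ must be.

\subsection{Matching bounds on the gap}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
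Suppose that $G(H)$ has maximum degree $\Delta'\le\Delta$, where $\Delta$ is
large. Use Proposition~\ref{prop:star} if $\Delta'\ge3$, and use $\pv(H)\le1$
otherwise. In both cases,
\begin{equation}
  \ee(\Delta'+1)\,\pv(H)\le\ee\ln\Delta+1 .
  \label{eq:upper-gap}
\end{equation}
Together with~\eqref{eq:classical}, this gives
$\gap(\Delta)\le\ee\ln\Delta+1$.

For the lower bound, fix $\eps\in(0,1)$ and let $B_h$ be the complete $b$-ary
tree of depth $h$. Set
\[
  n=\Bigl\lfloor\frac{\Delta}{b+1}\Bigr\rfloor,\qquad
  p=\frac{1+\eps}{\ee\Delta},\qquad
  \lambda=1-(1-p)^n .
\]
As $\Delta\to\infty$, the number $\lambda$ tends to
$1-\exp(-(1+\eps)/(\ee(b+1)))$. We can thus fix $b$ so that $\ee b\lambda>1$
for all large $\Delta$.

An independent set of $B_h[n]$ consists of a nonempty subset of each block in
an independent set of $B_h$. Hence $\Xi_{B_h[n]}(p)=\Xi_{B_h}(\lambda)$. Denote
this number by $z_h$, and put $z_{-1}=1$. Splitting at the root gives
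\[
  z_{h+1}=z_h^b-\lambda z_{h-1}^{b^2}.
\]
Suppose that $z_h>0$ for all $h$. Then $r_h=1-z_h/z_{h-1}^b$ is always less
than one. But $r_0=\lambda>0$ and
\[
  r_{h+1}=\lambda(1-r_h)^{-b}\ge\lambda\ee^{br_h}\ge\ee b\lambda\,r_h ,
\]
so $r_h$ is unbounded, a contradiction. Therefore $G=B_h[n]$ satisfies
$\ps(G)\le p$ for all sufficiently large $h$.

The graph $G$ is bipartite and has maximum degree at most $\Delta$. Every
system with dependency graph $G$ is therefore an edge system. By
Corollary~\ref{cor:blow-up}, every $H$ with $G(H)=G$ satisfies
\[
  \frac{\pv(H)}{\ps(G)}\ge\frac{1-\eps}{1+\eps}\,\ee\ln\Delta .
\]
Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\begin{remark}
He, Li, Sun, and Zhang proved that Shearer's bound is tight for the quantum
LLL. They also proved that the region for commuting projectors equals that of
the variable LLL when any two projectors share at most one qudit~\cite{HLSZ19}.
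Placing one qudit on each edge of the graphs above shows that commutation can
raise the threshold for frustration-freeness by a factor of
$(\ee-o(1))\ln\Delta$.
\end{remark}

\section{A Bipartite Family with Exponential MT Time}
\label{sec:path}

In this section, we prove Theorem~\ref{thm:bipartite}.

\subsection{Parity systems and the MT dynamics}

The \emph{parity system} on $G$ with modulus $k$ is the edge system in which
all variables are uniform on $\mathbb Z_k$ and
\[
  Y_v=X_v+\sum_{u\in N(v)}X_{uv},
  \qquad
  A_v=\{Y_v=0\}.
\]
Each event has probability $1/k$ and depends on every one of its variables.

\begin{lemma}
\label{lem:parity}
Initially, the sums $Y_v$ are independent and uniform. If MT resamples $A_v$,
then the sums $(Y_u)_{u\in N[v]}$ become independent and uniform, independently
of the past. All other sums are unchanged.
\end{lemma}

\begin{proof}
For the first assertion, condition on the edge variables. For the second,
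condition on the past. Each $Y_u$ with $u\in N(v)$ is then a shift of the fresh
variable $X_{uv}$. Given these variables as well, $Y_v$ is a shift of the fresh
variable $X_v$.
\end{proof}

\begin{remark}
Parity systems are easy for single-variable repair, as in~\cite{GHJ26}.
Resampling just one variable of a violated event changes the number of violated
events by at most $-1+2/k$ in expectation. For $k\ge3$, this procedure stops
after at most $m/(k-2)$ steps in expectation.
\end{remark}

\subsection{The first violated block}

\begin{proof}[Proof of Theorem~\ref{thm:bipartite}]
Let $n=\Delta/2$, let $B$ be a path with $L\ge3$ vertices, and let $G=B[n]$.
Then $G$ is bipartite, has maximum degree $\Delta$, and has $m=nL$ vertices.
Corollary~\ref{cor:blow-up} gives the first assertion.

Consider the parity system with modulus $n$. Number the blocks $1,\dots,L$
along the path, and index the events in increasing order of their blocks. Let
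$\Lambda_t$ be the first block that contains a violated event at time $t$, with
$\Lambda_t=L+1$ after termination. Let $\mathcal G_t$ record, for each
$t'\le t$, which events in blocks $1,\dots,\Lambda_{t'}$ were violated at time
$t'$. The choice made by the least-index rule is determined by $\mathcal G_t$.

We claim that, given $\mathcal G_t$, the events in blocks numbered at least
$\Lambda_t+2$ are violated independently with probability $1/n$. This holds at
time zero. Suppose that it holds at time $t$ and that $\Lambda_t=i\le L$. By
Lemma~\ref{lem:parity}, the next step randomizes the selected event and the
blocks $i-1$ and $i+1$. After the step, the selected event and the events in
blocks $i-1,i+1,i+2,\dots$ are thus violated independently with probability
$1/n$. We find $\Lambda_{t+1}\ge i-1$ by inspecting the blocks from left to
right. No later block is inspected, which proves the claim.

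A block with this distribution contains a violated event with probability
$\lambda=1-(1-1/n)^n>0.63$. If $i\ge2$, then $\Lambda_{t+1}=i-1$ with
probability $\lambda$. Otherwise $\Lambda_{t+1}-i$ is stochastically dominated
by a geometric variable $J\ge1$ with success probability $\lambda$. For
$z=1.01$,
\[
  \E[z^J]\le\frac{0.63z}{1-0.37z}<1.016,
  \qquad
  \E[z^{\Lambda_{t+1}-i}\mid\mathcal G_t]
  \le\frac{0.63}{1.01}+0.37\cdot1.016<1 .
\]
If $i=1$, then $\E[z^{\Lambda_{t+1}}\mid\mathcal G_t]\le z\,\E[z^J]\le z+1$.
Also $\E[z^{\Lambda_0}]\le2$. Hence $\E[z^{\Lambda_t}]\le t+2$, and Markov's
inequality gives
\[
  \Prob(\TMT\le t)\le(t+2)z^{-L}.
\]
Take $t=\lfloor z^{L/2}\rfloor$ and recall that $L/2=m/\Delta$.
\end{proof}

\section{A Hard Family for Every Selection Rule}
\label{sec:every-rule}

In this section, we prove Theorem~\ref{thm:every-rule} and
Corollary~\ref{cor:slack}. On $B[K_n]$, the blocks containing violated events
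evolve by the following process, a variant of the discrete Bak--Sneppen
model~\cite{BK01} in which the updated site is chosen adversarially.

\begin{definition}[The block process]
Each vertex of $B$ is initially \emph{active} with probability $\lambda$,
independently. At each step $t=0,1,\dots$, an adaptive rule selects an active
vertex $a_t$. Every $b\in N[a_t]$ then undergoes a \emph{trial}. The trial
succeeds with probability $\lambda$, independently of the past and of the other
trials, and $b$ is active afterwards exactly if it succeeds. Let $\tau$ be the
first time at which no vertex is active.
\end{definition}

\begin{proposition}
\label{prop:survival}
Let $\eps\in(0,1)$ and $r=1+\eps/2$. For every sufficiently large $d$, there is
$c>0$ with the following property. For every sufficiently large even $N$, there
is a $d$-regular graph $B$ on $N$ vertices such that
\[
  \Prob\bigl(\tau\le\exp(cN^{1/r})\bigr)\le\exp(-cN^{1/r})
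\]
for every adaptive rule and every $\lambda$ with $1+\eps/2\le d\lambda\le2$.
\end{proposition}

\subsection{Locally sparse base graphs}

Write $e_B(U)$ for the number of edges inside $U$. The next lemma is standard.
A version for cubic graphs is used in~\cite{GHJ26}.

\begin{lemma}
\label{lem:sparse}
For every $d\ge3$ and $\delta\in(0,1)$, there is $\beta>0$ such that, for all
large even $N$, some $d$-regular graph $B$ on $N$ vertices satisfies
\begin{equation}
  e_B(U)\le(1+\delta)|U|\qquad\text{whenever }|U|\le\beta N .
  \label{eq:sparse}
\end{equation}
\end{lemma}

\begin{proof}
Use the configuration model and take $\beta$ small. Fix $U$ with
$|U|=a\le\beta N$, and put $j=\lfloor(1+\delta)a\rfloor+1$. If $e_B(U)\ge j$,
then some $j$ half-edges of $U$ have partners in $U$ outside this set of $j$.
Exposing the partners in turn bounds the probability of this by
\[
  \binom{da}{j}\Bigl(\frac{2a}{N}\Bigr)^j
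  \le\Bigl(\frac{2\ee da}{N}\Bigr)^{(1+\delta)a}.
\]
Summing over $U$ shows that \eqref{eq:sparse} fails with probability at most
\[
  \sum_{1\le a\le\beta N}
  \Bigl[\ee(2\ee d)^{1+\delta}(a/N)^\delta\Bigr]^a .
\]
For small $\beta$, each bracket is at most $1/2$, and the sum tends to zero by
dominated convergence. The configuration is simple with probability bounded
away from zero~\cite{Bol80}.
\end{proof}

We now fix the constants. Put
\[
  \delta=\frac{\eps}{25},\qquad
  \rho=\frac{\delta^2}{7},\qquad
  \rho_1=\Bigl(\frac{\rho}{4}\Bigr)^r,\qquad
  \theta=d^{-(1+1/r)/2}.
\]
Choose $\nu\ge2$ so large that an exponential variable $\xi$ of rate $\nu$
satisfies $\E[\xi^r\ee^\xi]\le\rho_1/2$. Since $r>1$, every sufficiently large
$d$ satisfies
\begin{equation}
  d\ge\frac3\delta,\qquad
  5\theta d^{1/r}\le\frac\rho4,\qquad
  \frac2d(\ee^\nu-1)\le\nu\theta .
  \label{eq:choice}
\end{equation}
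Fix such a $d$, take $B$ and $\beta$ from Lemma~\ref{lem:sparse}, and let
\[
  q=\Bigl\lfloor\min\Bigl\{\beta,\frac1{3d}\Bigr\}\frac{N}{d+1}\Bigr\rfloor
  =\Theta(N).
\]

\subsection{Three estimates on the trials}

Fix a time $s$ and consider only the steps from $s$ onwards. List the distinct
selected vertices as $a^1,a^2,\dots$, in order of first selection. We use the
following terms.
\begin{itemize}
  \item A \emph{first trial} is the earliest trial on a vertex $b$, provided
  that $b$ is not the vertex selected in that step. It takes place during the
  first selection of a neighbor of $b$.
  \item The number $\zeta_j$ counts the successful trials on the $d$ neighbors
  of $a^j$ during the first selection of $a^j$.
  \item The \emph{return trials} of $a^j$ are the trials on $a^j$ during or
  after its first selection. If $\omega_{j,1},\omega_{j,2},\ldots\in\{0,1\}$
  are their outcomes, put
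  \[
    \xi_j=\sup_{t\ge0}\Bigl(\sum_{i=1}^t\omega_{j,i}-\theta t\Bigr).
  \]
\end{itemize}
We extend all these sequences by fresh independent trials if the process does
not supply enough of them. The type of a trial is decided before its outcome is
drawn. Hence the first trials are independent with success probability
$\lambda$, and the $\zeta_j$ are independent $\operatorname{Bin}(d,\lambda)$
variables. Likewise, we may read the return trials of $a^j$ from the $j$th row
of a table of independent outcomes, as in~\cite{MT10}. Thus the $\xi_j$ are
independent.

\begin{lemma}
\label{lem:estimates}
With probability at least $1-\exp(-\Omega(N^{1/r}))$, uniformly in $s$, in
$\lambda$, and in the rule, the following statements hold.
\begin{enumerate}
  \item[(a)] Among the earliest $\lceil(1-2\delta)dq\rceil$ first trials, at
  least $(1-3\delta)\lambda dq$ succeed.
  \item[(b)] $\sum_{j\le q}\zeta_j^2\le7q$.
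  \item[(c)] $\sum_{j\le q}\xi_j^r\le\rho_1q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (a) follows from Chernoff's bound. Statement (b) follows from
Hoeffding's inequality, since $\zeta_j\le d$ and
$\E[\zeta_j^2]\le d\lambda+(d\lambda)^2\le6$. Both fail with probability
$\ee^{-\Omega(q)}$.

For (c), the last condition in~\eqref{eq:choice} gives
$\E[\ee^{\nu(\omega_{j,i}-\theta)}]\le1$. The maximal inequality for
nonnegative supermartingales then gives $\Prob(\xi_j\ge x)\le\ee^{-\nu x}$. In
particular, $\E[\xi_j^r\ee^{\xi_j}]\le\rho_1/2$, and
\[
  \Prob\Bigl(\max_{j\le q}\xi_j>q^{1/r}\Bigr)\le q\exp(-q^{1/r}).
\]
Let $\chi_j=q^{1/r-1}\xi_j^r\,\one\{\xi_j\le q^{1/r}\}$. Then $\chi_j\le\xi_j$,
so
\[
  \E[\ee^{\chi_j}]\le1+\E[\chi_j\ee^{\chi_j}]
  \le\exp\bigl(q^{1/r-1}\rho_1/2\bigr).
\]
By Markov's inequality, $\sum_{j\le q}\chi_j>\rho_1q^{1/r}$ has probability at
most $\exp(-\rho_1q^{1/r}/2)$. Outside these two exceptional events, (c) holds.
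\end{proof}

\subsection{The final steps before termination}

Let $\mathcal E_s$ be the event that $s<\tau<\infty$ and that exactly $q$
distinct vertices are selected in steps $s,\dots,\tau-1$. On this event, write
$W=\{a^1,\dots,a^q\}$.

\begin{lemma}[Repeated selections are rare]
\label{lem:repeats}
If $\mathcal E_s$ and (c) hold, then at most $\rho q$ vertices of $W$ are
selected more than once from step $s$ onwards.
\end{lemma}

\begin{proof}
Let $A$ be the adjacency matrix of the subgraph induced by $W$.
By~\eqref{eq:sparse}, each subgraph of it has a vertex of degree at most two.
We can therefore orient its edges so that all outdegrees are at most two. Thus
$A=P+P^\top$, where $P$ has row sums at most $2$ and column sums at most $d$.
By H\"older's inequality, a nonnegative matrix with row sums at most $a$ and
column sums at most $b$ has $\ell^r$ operator norm at most $a^{1-1/r}b^{1/r}$.
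Since $r\le2$,
\[
  \|I+A\|_{r\to r}\le1+4d^{1/r}\le5d^{1/r}.
\]

Suppose that $a^j$ is selected $1+y_j$ times. Each selection includes a trial
on the selected vertex. Between two consecutive selections of $a^j$, counting
the trial made in the earlier one, some return trial of $a^j$ must therefore
succeed. So $a^j$ has at least $y_j$ successful return trials. It has at most
$((I+A)(\one+y))_j$ return trials in total. The definition of $\xi_j$ gives the
coordinatewise inequality
\[
  0\le y\le\theta(I+A)(\one+y)+\xi .
\]
Taking $\ell^r$ norms and using~\eqref{eq:choice} and (c), we obtain
\[
  \|y\|_r\le\frac\rho4\bigl(q^{1/r}+\|y\|_r\bigr)+\frac\rho4q^{1/r}.
\]
Hence $\|y\|_r\le\rho q^{1/r}$. The coordinates of $y$ are integers, so at most
$\rho^rq\le\rho q$ of them are nonzero.
\end{proof}

\begin{lemma}[Too many violations to remove]
\label{lem:counting}
The event $\mathcal E_s$ and the statements (a), (b), and (c) cannot all hold.
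\end{lemma}

\begin{proof}
Suppose that they do. Let $Y$ be the set of vertices outside $W$ with a
neighbor in $W$, and let $Y_2\subseteq Y$ consist of those with at least two
such neighbors. Since $|W\cup Y|\le(d+1)q\le\beta N$, we may
apply~\eqref{eq:sparse} to all subsets of $W\cup Y$.

We first bound the number of successful first trials from below. There are
$dq-e_B(W)\ge(d-2)q$ edges that meet $W$, and all of them lie in $W\cup Y$.
Thus $(d-2)q\le(1+\delta)(q+|Y|)$, which gives
\[
  |Y|\ge\bigl((1-\delta)d-3\bigr)q\ge(1-2\delta)dq .
\]
Every vertex of $Y$ undergoes a first trial. By (a), the number of successful
first trials is at least
\begin{equation}
  (1-3\delta)\lambda dq\ge(1-3\delta)\Bigl(1+\frac{25}2\delta\Bigr)q
  >(1+4\delta)q .
  \label{eq:many}
\end{equation}

We now bound the same number from above. A first trial on $b\in W$ is caused by
a neighbor that is selected before $b$. Distinct such trials correspond to
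distinct edges inside $W$, so there are at most $e_B(W)$ of them. There are
$|Y_2|$ first trials on $Y_2$. Applying~\eqref{eq:sparse} to $W\cup Y_2$ gives
$e_B(W)+2|Y_2|\le(1+\delta)(q+|Y_2|)$, and therefore
\[
  e_B(W)+|Y_2|\le\frac{1+\delta}{1-\delta}\,q\le(1+3\delta)q .
\]

It remains to consider a successful first trial on $b\in Y\setminus Y_2$. Every
trial on $b$ is caused by its unique neighbor $a^j\in W$. Since $b$ is inactive
at time $\tau$, the vertex $a^j$ is selected again. By
Lemma~\ref{lem:repeats}, statement (b), and the Cauchy--Schwarz inequality, the
number of these trials is at most
\[
  \sum_{j:\,y_j\ge1}\zeta_j\le\sqrt{\rho q\cdot7q}=\delta q .
\]
Altogether, at most $(1+4\delta)q$ first trials succeed. This
contradicts~\eqref{eq:many}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:survival}]
Since $\lambda\ge1/d$, Chernoff's bound shows that with probability
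$1-\ee^{-\Omega(N)}$ more than $N/(3d)\ge(d+1)q$ vertices are initially active.
Suppose that this happens and that $\tau\le t$. Each initially active vertex
undergoes a trial, so at least $q$ distinct vertices are selected. The number
of distinct vertices selected in steps $s,\dots,\tau-1$ changes by at most one
when $s$ decreases by one. Hence $\mathcal E_s$ holds for some $s<t$.
Lemmas~\ref{lem:estimates} and~\ref{lem:counting} give
\[
  \Prob(\tau\le t)\le\ee^{-\Omega(N)}+t\exp\bigl(-\Omega(N^{1/r})\bigr).
\]
Take $t=\lfloor\exp(cN^{1/r})\rfloor$ with $c$ sufficiently small.
\end{proof}

\subsection{Completing the MT lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:every-rule}]
Set
\[
  n=\Bigl\lfloor\frac{\Delta}{d+1}\Bigr\rfloor,\qquad
  k=\Bigl\lceil\frac{\Delta}{1+\eps}\Bigr\rceil,\qquad
  \lambda=1-(1-1/k)^n .
\]
As $\Delta\to\infty$, the number $\lambda$ tends to $1-\exp(-(1+\eps)/(d+1))$.
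We can thus fix $d$, depending only on $\eps$, so that
Proposition~\ref{prop:survival} applies and $1+\eps/2\le d\lambda\le2$ for all
large $\Delta$.

Let $B$ be a graph from that proposition, and let $G=B[K_n]$. Then $G$ has
$m=nN$ vertices and degree $(d+1)n-1\le\Delta$. Corollary~\ref{cor:blow-up}
gives the first assertion.

Consider the parity system on $G$ with modulus $k$. Its events have probability
$1/k\le(1+\eps)/\Delta$. Call a block active if it contains a violated event.
The closed neighborhood of a vertex in block $a$ is exactly the union of the
blocks in $N[a]$. By Lemma~\ref{lem:parity}, every selection rule for MT
therefore induces the block process on $B$ with parameter $\lambda$, and
$\TMT=\tau$. Since $n$ is fixed and $1/r>1-\eps$, we have
$\exp(cN^{1/r})\ge2^{m^{1-\eps}}$ for all large $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slack}]
By~\eqref{eq:upper-gap}, probabilities at most $\pv(H)/(\ee\ln\Delta+1)$
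satisfy the symmetric LLL condition, so MT takes $O(m)$ expected steps. For the
converse, apply Theorem~\ref{thm:every-rule} with $\eps/2$ in place of $\eps$.
The hard systems have probabilities at most
\[
  \frac{1+\eps/2}{1-\eps/2}\cdot\frac{\pv(H)}{\ln\Delta}
  \le\frac{\pv(H)}{(1-\eps)\ln\Delta}.
  \qedhere
\]
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We have shown that knowledge of the underlying variables can improve Shearer's
symmetric threshold by a factor of $(\ee+o(1))\ln\Delta$, and by no more. The
full improvement occurs on slowly growing graphs, where edge systems reach the
largest threshold that a vertex of degree $\Delta$ allows. The MT algorithm can
miss all but a constant factor of this improvement. The existence proof treats
the variables of an event one at a time, whereas the algorithm resamples them
together and disturbs every neighbor.

Three questions remain open. First, the optimal slack for MT lies between
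$(1-o(1))\ln\Delta$ and $(\ee+o(1))\ln\Delta$, and we have not determined the
constant. Second, the graphs in Theorem~\ref{thm:every-rule} contain triangles,
so that theorem concerns the threshold of an event--variable graph. For the
threshold of a dependency graph, our lower bound covers only the least-index
rule. Third, the proof of Theorem~\ref{thm:lll} is not constructive. It would
be interesting to find an efficient algorithm for its whole range, possibly one
that changes a single variable in each step.

\section*{AI methodology}
\addcontentsline{toc}{section}{AI methodology}
This paper, including its proofs, was produced by an AI system (Claude). The
proofs have not been checked by a human referee or by a proof assistant.

\end{document}
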